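\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ev}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cost}{cost}

\title[Jensen--Varadhan large deviations]{Jensen--Varadhan large deviations at the edge of multilevel Dyson Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

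\begin{abstract}
We prove the full hydrodynamic large deviation principle, from arbitrary deterministic initial data, for the Brownian exclusion process that Gorin and Shkolnikov found at the edge of multilevel Dyson Brownian motions. The rate function is the positive entropy production in the Burgers equation, as predicted by Jensen and Varadhan. No exact transition formulas are known for this process, and none are used. The rightmost particles of the first $N$ levels of the multilevel process itself obey the same large deviation principle, although their interaction is not local. The main analytic step shows that every weak solution of finite cost is approximated, together with its cost, by solutions generated by finitely many non-entropic shocks.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns rare events for the largest eigenvalues of general $\beta$ random matrices and for particle systems with local interactions. The two subjects were linked by Gorin and Shkolnikov. Fix $\beta\ge4$ and put $\theta=\beta/2$. The multilevel Dyson Brownian motion of \cite{GS1} is the array of interlacing particles which starts from zero and solves
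\begin{equation}\label{eq_X}
\dd X^k_i=\sum_{j=1}^{k-1}\frac{(\theta-1)\,\dd t}{X^k_i-X^{k-1}_j}-\sum_{j\ne i}\frac{(\theta-1)\,\dd t}{X^k_i-X^k_j}+\dd W^k_i,\qquad 1\le i\le k,
\end{equation}
with independent standard Brownian motions $W^k_i$. At a fixed time it is the general $\beta$ analogue of the eigenvalues of the corners of a Gaussian matrix. It is shown in \cite{GS2} that, on a bounded number of high levels and over a bounded time, the spacings between the rightmost particles $X^k_k$ converge to those of a stationary version of the local system
\begin{equation}\label{eq_Z}
\dd Z_1=\dd B_1,\qquad \dd Z_k=\frac{(\theta-1)\,\dd t}{Z_k-Z_{k-1}}+\dd B_k,\quad k\ge2.
\end{equation}
Here the $B_k$ are again independent standard Brownian motions. This is a Brownian relative of the totally asymmetric simple exclusion process (TASEP), but it is not known to be exactly solvable.

\medskip

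We follow $N$ particles over a time of order $N$. Fix $T>0$. For a process $U=(U_1,\dots,U_N)$ define the height function
\[
h^U(x,t)=\frac{\theta}{N}\,\#\{k\le N:\ U_k(Nt)<Nx\},\qquad x\in\rr,\ 0\le t\le T.
\]
It belongs to the space $\C$ of functions $h(x,t)=\theta\,\nu_t((-\infty,x))$, where $t\mapsto\nu_t$ is a weakly continuous path of probability measures. We give $\C$ the uniform L\'evy metric
\[
d(h,g)=\inf\{\eps:\ h(x-\eps,t)-\eps\le g(x,t)\le h(x+\eps,t)+\eps\ \text{ for all }x,t\},
\]
and use the same letter for the distance between profiles at fixed times. In equilibrium at density $\rho$ the particles of \eqref{eq_Z} move with speed $\alpha=\theta\rho$. The hydrodynamic equation is therefore
\begin{equation}\label{eq_HJ}
\partial_th+\alpha^2=0,\qquad \alpha=\partial_xh,
\end{equation}
so that $\alpha$ solves the Burgers equation. We call $h\in\C$ a \emph{weak solution} if $\alpha\in L^2_{\rm loc}$ and \eqref{eq_HJ} holds in distributions on $\rr\times(0,T)$. There are many weak solutions, and the law of large numbers selects the entropy solution.

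\medskip

Jensen \cite{J} and Varadhan \cite{V} proposed that in asymmetric particle systems every other weak solution appears with probability $e^{-NI}$, where $I$ is the positive part of its entropy production. For TASEP they proved the upper bound, and the lower bound for special solutions; see also \cite{Vi}. The obstacle to a general lower bound is analytic. One has to approximate an arbitrary weak solution by simple ones without increasing the cost. The same obstacle appears for viscous and stochastic conservation laws in \cite{BBMN}, \cite{Mar}. Quastel and Tsai \cite{QT} obtained a complete large deviation principle for TASEP from its determinantal transition formulas. Their rate function is the entropy production on elementary solutions, and is extended to other paths by a limiting procedure. Related results for the directed landscape are in \cite{DDV}, \cite{DT}. For non-integrable diffusions similar to \eqref{eq_Z}, fluctuation exponents and one-point tail bounds are proved in \cite{LNS}, \cite{LS}. To our knowledge, the full principle has not been established for a non-integrable system, and the lower bound has not been matched with the entropy production of a general weak solution in any asymmetric particle system.

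\medskip

We use the form of the functional that involves all entropies, as in \cite{BBMN}. For a weak solution $h$ and $c>0$ consider the distribution
\[
m_c=\partial_t(c-\alpha)_++\partial_x(c^2-\alpha^2)_+
\]
on $\rr\times(0,T)$. Let $\|m^+\|$ be the supremum of $\langle m,\zeta\rangle$ over test functions $0\le\zeta\le1$. When it is finite, $m$ is a Radon measure and $\|m^+\|$ is the mass of its positive part. Given an initial profile $h_0$, set
\begin{equation}\label{eq_I}
I(h)=\int_0^\infty\|m_c^+\|\,\frac{\dd c}{c}
\end{equation}
if $h$ is a weak solution with $h(\cdot,0)=h_0$, and $I(h)=\infty$ otherwise. For example, a jump of $\alpha$ from $\alpha_-$ on the left to $\alpha_+$ on the right is free if $\alpha_->\alpha_+$. If $\alpha_-<\alpha_+$, it costs $\frac12(\alpha_+^2-\alpha_-^2)-\alpha_-\alpha_+\log(\alpha_+/\alpha_-)$ per unit time.

\begin{theorem}\label{Thm_local}
Let $\beta\ge4$. Start \eqref{eq_Z} from deterministic points $Z_1(0)\le\dots\le Z_N(0)$ whose rescaled empirical measures converge weakly to a probability measure, with profile $h_0$. Then $I$ has compact level sets, and for every Borel set $A\subset\C$
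\[
-\inf_{A^\circ}I\le\liminf_{N\to\infty}\frac1N\log\pp(h^Z\in A)\le\limsup_{N\to\infty}\frac1N\log\pp(h^Z\in A)\le-\inf_{\overline A}I.
\]
\end{theorem}

The second result extends the connection found in \cite{GS2} to macroscopic scales and exponentially unlikely events.

\begin{theorem}\label{Thm_edge}
Let $\beta\ge4$ and $U=(X^1_1,X^2_2,\dots,X^N_N)$. Then $h^U$ satisfies the large deviation principle of Theorem \ref{Thm_local}, with the same rate function and with $h_0=\theta\,\one_{\{x>0\}}$.
\end{theorem}

\begin{rmk}
Theorem \ref{Thm_edge} concerns all levels and all times at once. This includes a low level at an early time jointly with a high level at a later time, where no formula for the joint law is known. The parameter $\beta$ enters the rate function only through the total mass $\theta$.
\end{rmk}

Both theorems rest on a statement about the Burgers equation, which assumes no regularity of $\alpha$. Its second part identifies \eqref{eq_I} with the functional in its original form, which uses only the thermodynamic entropy.

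\begin{theorem}[Theorem \ref{Thm_approx} and Proposition \ref{Prop_single}]\label{Thm_PDE}
Let $h$ be a weak solution with initial profile $h_0$.
\begin{enumerate}[(i)]
\item If $I(h)<\infty$, there are weak solutions $h_j\to h$, each generated by finitely many straight non-entropic shocks, with $I(h_j)\to I(h)$.
\item If $\alpha$ is locally bounded, then, with infinite values allowed,
\[
I(h)=\|\mu^+\|,\qquad \mu=\partial_t(\alpha\log\alpha)+\partial_x\big(\alpha^2\log\alpha+\tfrac12\alpha^2\big).
\]
\end{enumerate}
\end{theorem}

\begin{rmk}
The restriction $\beta\ge4$ is the one made in \cite{GS2}. We do not prove part (ii) for unbounded densities; it is not needed for Theorems \ref{Thm_local} and \ref{Thm_edge}.
\end{rmk}

Several ideas come from earlier work. Describing a rare event by a network of paths, and merging paths that come close, follows \cite{DDV}. The exponential identity in Lemma \ref{Lemma_onepoint} goes back to \cite{R}, \cite{EJS}, and was used for diffusions in \cite{LNS}. The sign of the determinant in Lemma \ref{Lemma_step} is the one behind compensated compactness \cite{T}, and it was applied to the height function in \cite{DOW}. Structure theorems for bounded solutions with finite entropy production are in \cite{LO}, \cite{Ma}; we do not rely on them. The main new ingredient is Lemma \ref{Lemma_step}, which bounds the one-point rate function by the entropy production with constant exactly one. Random matrices are used even for the local system: the largest eigenvalue supplies the one-point lower bound.

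\medskip

Section \ref{Sec_prelim} collects comparison principles and one-point estimates. Section \ref{Sec_rate} is deterministic and proves Theorem \ref{Thm_PDE}(i). Section \ref{Sec_LDP} proves Theorems \ref{Thm_local} and \ref{Thm_edge}. Section \ref{Sec_app} proves Theorem \ref{Thm_PDE}(ii).

\section{Preliminaries}\label{Sec_prelim}

We use the following facts from \cite{GS1}, \cite{GS2}. The particles in \eqref{eq_X} do not collide at positive times. With $\Delta$ the Vandermonde determinant, the first $N$ levels have at time $t$ the density
\begin{equation}\label{eq_density}
p_t(x)\propto e^{-|x^N|^2/2t}\,\Delta(x^N)^\theta\prod_{k=2}^N\bigg(\frac{\prod_{i,j}|x^k_i-x^{k-1}_j|}{\Delta(x^k)\Delta(x^{k-1})}\bigg)^{\theta-1},
\end{equation}
and level $N$ has density proportional to $\Delta(x)^\beta e^{-|x|^2/2t}$. Solutions of \eqref{eq_Z} from strictly ordered data never collide \cite[Theorem 4.5]{GS2}. If the lowest particle is given a drift $b>0$, then independent Gamma gaps of shape $\theta$ and rate $b$ are invariant \cite[Proposition 5.1]{GS2}.

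Put $f(g)=(\theta-1)/g$ and $f(\infty)=0$. Consider a continuous process $U=(U_l,\dots,U_N)$ on $[s,\infty)$, strictly ordered after time $s$, for which $U_k-B_k$ has a locally integrable derivative on $(s,\infty)$, called the drift. Put $U_{l-1}=-\infty$. We call $U$ a \emph{subsolution} if the drift of $U_k$ is at most $f(U_k-U_{k-1})$, and a \emph{supersolution} if it is at least this quantity. The \emph{comparison principle} says that for a subsolution $U$, a supersolution $V$ and a constant $r$, the inequality $U\le V+r$ at time $s$ persists. It follows by induction on $k$: while $U_k>V_k+r$, the gap of $U$ exceeds that of $V$, so $U_k-V_k$ cannot increase.

In particular, solutions are $1$-Lipschitz in their initial data for the supremum norm. We use this to define them from data with ties. By Fatou's lemma the gaps of the limit are positive at almost every time, hence at all positive times, and the limit solves \eqref{eq_Z}.

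Let $L_{l,k}(s,t)$, $k\ge l$, be the solution with lowest index $l$ started from zero at time $s$. It depends only on the increments of $B_l,\dots,B_k$ on $[s,t]$. Comparison gives
\begin{equation}\label{eq_super}
Z_k(t)\ge Z_l(s)+L_{l,k}(s,t),\qquad L_{l,k}(s,t)\le L_{1,N}(s,t).
\end{equation}
The first inequality is nearly an equality for the best $l$.

\begin{lemma}\label{Lemma_max}
Every subsolution $(U_1,\dots,U_N)$ satisfies, for $s<t\le NT$,
\[
U_k(t)\le\max_{l\le k}\big[U_l(s)+L_{l,k}(s,t)\big]+C\sqrt N\log N,\qquad C=C(\theta,T).
\]
\end{lemma}

\begin{proof}
Let $\kappa=N^{-1/2}$ and
\[
V_k(t)=\frac1\kappa\log\sum_{l\le k}e^{\kappa(U_l(s)+L_{l,k}(s,t))}+(\theta-1)\kappa(t-s).
\]
Let $w_l$ be the summands divided by their sum. Put $g_l=L_{l,k}-L_{l,k-1}$ for $l<k$, and $g_k=\infty$. The drift of $V_k$ is $\sum_lw_lf(g_l)+(\theta-1)\kappa$, and $\sum_lw_le^{-\kappa g_l}=e^{-\kappa(V_k-V_{k-1})}$. The function $\max(1/g,\kappa/2)$ is convex in the variable $e^{-\kappa g}$, and lies between $1/g$ and $1/g+\kappa/2$. By Jensen's inequality $V$ is a supersolution. Since $V(s)\ge U(s)$, comparison finishes the proof.
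\end{proof}

Next we compare with \eqref{eq_X}. For $k\ge2$ and $z>X^k_{k-1}$, interlacing gives
\begin{equation}\label{eq_Psi}
\Psi_k(z):=\sum_{i<k}\frac1{z-X^k_i}-\sum_{j<k-1}\frac1{z-X^{k-1}_j}=\int_{S_k}\frac{\dd r}{(z-r)^2},
\end{equation}
where $S_k=(-\infty,X^k_1]\cup\bigcup_{j<k-1}[X^{k-1}_j,X^k_{j+1}]$. The drift of $X^k_k$ is
\begin{equation}\label{eq_drift}
b_k=f(X^k_k-X^{k-1}_{k-1})-(\theta-1)\Psi_k(X^k_k),\qquad 0\le\Psi_k(X^k_k)\le\frac1{X^k_k-X^k_{k-1}}.
\end{equation}
Thus $(X^k_k)_k$ is a subsolution with nonnegative drifts, for the noise $B_k=W^k_k$. The second line $(X^k_{k-1})_{k\ge2}$ is a subsolution for the independent noise $W^k_{k-1}$. To see this, pair the term of $X^{k-1}_j$ in \eqref{eq_X} with that of $X^k_{j+1}$ for $j\ne k-2$. Each pair is nonpositive, as is the remaining term of $X^k_1$ when $k\ge3$.

The one-point rate function is
\begin{equation}\label{eq_psi}
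\psi(x,y,t)=\int_0^\infty(cx-c^2t-y)_+\,\frac{\dd c}c,\qquad t>0.
\end{equation}
It is homogeneous of degree one, nondecreasing in $x$, and infinite for $y<0$. For $y\ge0$ it is continuous, vanishes when $x\le2\sqrt{yt}$, and otherwise satisfies $\partial_x\psi=\sqrt{x^2-4yt}/t$. For $x>0$ it tends to infinity as $t\to0$.

\begin{lemma}\label{Lemma_onepoint}
\begin{enumerate}[(i)]
\item $\pp(L_{1,n}(0,t)\ge x)\le e^{-\psi(x,\theta n,t)}$.
\item If $n\ge1$ and $\theta n/N\to y$, then $\pp(L_{1,n}(0,Nt)\ge Nx)\ge e^{-N\psi(x,y,t)-o(N)}$.
\item For $\eps>0$ there is $\gamma>0$ with $\pp\big(L_{1,n}(0,t)\le(2-\eps)\sqrt{\theta nt}\big)\le e^{-\gamma n^2}$ for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<a<b$. Add a particle $Z_0$ which starts from $0$ with drift $a$, and give the $n$ gaps above it independent Gamma laws of rate $b$. Then $Z_n\ge L_{1,n}$. Tilting by $e^{(b-a)Z_0(t)}$ changes the drift to $b$, which makes the gaps stationary. Hence
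\[
\ev\, e^{(b-a)Z_n(t)}=e^{(b^2-a^2)t/2}\,(b/a)^{\theta n}.
\]
Markov's inequality, with $a,b$ the roots of $c^2t-cx+\theta n$, gives (i).

By \eqref{eq_drift} and comparison, $L_{1,n}(0,t)\ge X^n_n(t)$. The variable $X^n_n(t)/\sqrt{\theta nt}$ satisfies a large deviation principle at speed $n$ with rate $\theta\int_2^s\sqrt{r^2-4}\,\dd r$ at $s\ge2$. The empirical measure of level $n$, rescaled in the same way, satisfies one at speed $n^2$ whose good rate function vanishes only at the semicircle law. See \cite[Theorems 2.6.6 and 2.6.1]{AGZ}. These give (iii), and (ii) for $y>0$. For $y=0$ use $L_{1,n}\ge B_1$ and $\psi(x,0,t)=x_+^2/2t$.
\end{proof}

\begin{lemma}\label{Lemma_modulus}
Let $U$ be a subsolution with nonnegative drifts. For $\delta,K>0$ there is $\tau>0$ such that, for every fixed partition of $[0,T]$ of mesh at most $\tau$ and all large $N$, the following hold outside an event of probability $e^{-KN}$:
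\begin{enumerate}[(a)]
\item $L_{l,k}(Ns,Nt)\le\delta N$ for all $l\le k\le N$ and consecutive partition times $s<t$;
\item $|U_k(Nt)-U_k(Ns)|\le\delta N$ for all $k\le N$ and $s,t\in[0,T]$ with $|t-s|\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq_super} and Lemma \ref{Lemma_onepoint}(i). For (b), the function $U_k-B_k$ is nondecreasing, and the increment of $U_k$ between two grid times is at most $L_{1,N}$ by comparison. Combine (a) with Gaussian bounds on the oscillations of the $B_k$.
\end{proof}

\begin{lemma}\label{Lemma_cone}
Let $U=Z$ and $\eps,K>0$. For large $N$, outside an event of probability $e^{-KN}$,
\begin{gather}
U_k(Nt)\ge U_l(Ns)+N\big(2\sqrt{\theta(k-l)(t-s)/N}-\eps\big)\quad\text{for }k-l\ge\eps N,\label{eq_cone1}\\
h^U(x-\eps,t)\le h^U(z,s)+\frac{(x-z)_+^2}{4(t-s)}+\eps\quad\text{for }x,z\in\rr,\label{eq_cone2}
\end{gather}
simultaneously for all $0\le s<t\le T$.
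\end{lemma}

\begin{proof}
For $s,t$ in a fixed finite grid, \eqref{eq_cone1} follows from \eqref{eq_super} and Lemma \ref{Lemma_onepoint}(iii). Lemma \ref{Lemma_modulus}(b) extends it to all times. To obtain \eqref{eq_cone2}, apply \eqref{eq_cone1} with a smaller $\eps$ to the first particle $l$ with $U_l(Ns)\ge Nz$.
\end{proof}

\section{Analysis of the rate function}\label{Sec_rate}

Mollifying \eqref{eq_HJ} and integrating along straight lines shows that every weak solution satisfies
\begin{equation}\label{eq_HL}
h(x,t)\le h(z,s)+\frac{(x-z)_+^2}{4(t-s)},\qquad 0\le s<t\le T.
\end{equation}
The entropy solution is $h^0(x,t)=\inf_z[h_0(z)+(x-z)_+^2/4t]$. It is Lipschitz away from $t=0$ and has $m_c\le0$ for all $c$.

We regard $P=(x_P,y_P,t_P)$ as a position, a height and a time. Put
\[
h_P(x,t)=y_P+\frac{(x-x_P)_+^2}{4(t-t_P)}\quad\text{for }t>t_P,
\]
and $h_P=\infty$ otherwise. We say that $Q$ \emph{dominates} $P$ if $t_P=t_Q$, $x_P\le x_Q$ and $y_P\ge y_Q$.

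\begin{definition}
A \emph{network} $F$ consists of times $0<t_0<\dots<t_J\le T$ and finitely many segments $e=[P,Q]$, called edges. Each edge joins consecutive times $t_P<t_Q$ and has $y_P\le y_Q$. Its initial point $P$ either satisfies $t_P=t_0$ and $y_P\ge h^0(x_P,t_0)$, or is dominated by the terminal point of another edge. We set
\[
h_e=\inf_{P'\in e}h_{P'},\qquad h_F=\min\big(h^0,\min_eh_e\big),\qquad \cost(F)=\sum_{e=[P,Q]}\psi(Q-P).
\]
\end{definition}

This section proves the following three statements.

\begin{proposition}\label{Prop_network}
For every network, $h_F$ is a weak solution and $I(h_F)\le\cost(F)$.
\end{proposition}

\begin{proposition}\label{Prop_compact}
The sets $\{I\le M\}$ are compact in $\C$.
\end{proposition}

\begin{theorem}\label{Thm_approx}
If $I(h)<\infty$ and $\eps>0$, there is a network $F$ with $d(h,h_F)\le\eps$ and $\cost(F)\le I(h)$.
\end{theorem}

Together they give Theorem \ref{Thm_PDE}(i). Below, $\nabla=(\partial_t,\partial_x)$, and
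\[
A_c=(c-\alpha)_+\,(1,\alpha+c),\qquad R_c=(\alpha-c)\,(1,\alpha+c),\qquad c\in\rr.
\]
The field $A_c$ is bounded, vanishes for $c\le0$, and has divergence $m_c$ for $c>0$. The field $R_c$ is the rotated gradient of $h-cx+c^2t$.

\begin{proof}[Proof of Proposition \ref{Prop_network}]
Consider one edge, with $Q-P=(t_Q-t_P)(v,w,1)$. If $v\le2\sqrt w$, then $h_e=h_P$, which is a $C^1$ solution for $t>t_P$. Otherwise let $0\le\alpha_-<\alpha_+$ be the roots of $c^2-vc+w$. Minimizing over the edge shows that $h_e$ is affine with slope $\alpha_-$ to the left of the edge and slope $\alpha_+$ to its right. These two pieces fill the regions swept by the rays of speeds $2\alpha_\pm$ that leave the edge. Outside them $h_e=h_P$, and between them, after time $t_Q$, we have $h_e=h_Q$. So $\alpha$ is continuous off the edge. On the edge,
\[
m_c=(c-\alpha_-)_+(\alpha_+-c)_+\,\dd t=(cv-c^2-w)_+\,\dd t.
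\]
In both cases $\int\|m_c^+\|\,\dd c/c=\psi(Q-P)$.

Next let $h',h''$ be locally Lipschitz solutions, and let $\chi$ increase smoothly from $0$ to $1$. With $\chi$ evaluated at $h''-h'$,
\[
\dive\big(\chi A_c'+(1-\chi)A_c''\big)=\chi m_c'+(1-\chi)m_c''+\dot\chi\,\nabla(h''-h')\cdot(A_c'-A_c'').
\]
The last scalar product vanishes unless $c$ lies between $\alpha'$ and $\alpha''$. If $\alpha'<c<\alpha''$, it equals $(\alpha'-\alpha'')(c-\alpha')(\alpha''-c)<0$, and the other order is symmetric. Letting $\chi$ tend to a step function shows that $\min(h',h'')$ has $m_c\le(m_c')^++(m_c'')^+$.

Now add the edges to $h^0$ one at a time, in order of time. Let $h'$ be the current profile, assumed Lipschitz away from $t=0$, and let $e=[P,Q]$ be the next edge. Since $h'(x_P,t_P)\le y_P$, we have $h'\le y_P+C(x-x_P)_+$ for $t\ge t_P$. Therefore $h_e<h'$ only in a sector $0<x-x_P<C'(t-t_P)$, where $h_e$ has bounded gradient. So $\min(h',h_e)$ is again Lipschitz away from $t=0$. The field $A_c$ changes only in the sector, and a bounded field has no divergence concentrated at its tip. The previous paragraph applies for $t>t_P$, so $I$ grows by at most $\psi(Q-P)$.
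\end{proof}

We will use test functions that depend on $h$. Let $G=G(x,t,h(x,t))$, where $G$ is smooth, takes values in $[0,1]$, and vanishes for $(x,t)$ outside a compact subset of an open set $O$. Then for every constant $\lambda$
\begin{equation}\label{eq_test}
-\iint\nabla G\cdot(A_c+\lambda R_c)\le m_c^+(O),
\end{equation}
with $m_c=0$ for $c<0$. For $A_c$ this follows by mollifying $G\in W^{1,1}$. The product $\nabla G\cdot R_c$ is the Jacobian of two smooth functions of $(x,t,h)$. It is affine in $\nabla h$, so it is integrable, and its integral vanishes by smooth approximation of $h$ in $W^{1,1}_{\rm loc}$.

For $I(h)<\infty$ define the finite measure $\M=\int_0^\infty m_c^+\,\dd c/c$. Call $t\in(0,T)$ \emph{regular} if $h(\cdot,t)$ is continuous. Almost every time is regular.

\begin{lemma}\label{Lemma_step}
Let $I(h)<\infty$. Let $s_0<s_1$ be regular times and let $\delta>0$ satisfy $\psi(\delta,\theta,s_1-s_0)>I(h)$. For every $x_1$ there is $x_0\in[x_1-\delta,x_1+\delta]$ such that
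\[
\psi\big(x_1-x_0,\ h(x_1,s_1)-h(x_0,s_0),\ s_1-s_0\big)\le\M(O),\qquad O=(x_1-\delta,x_1+\delta)\times(s_0,s_1).
\]
In particular $h(x_0,s_0)\le h(x_1,s_1)$.
\end{lemma}

\begin{proof}
For $c\in\rr$ put
\[
D_c(x,t)=c(x_1-x)-c^2(s_1-t)-h(x_1,s_1)+h(x,t),\qquad\nabla D_c=(\alpha-c)\,(-\alpha-c,\,1).
\]
Let $\pi(\dd c)=\dd c/|c|$ on $\eps\le|c|\le1/\eps$. Let $\varphi$ be smooth with $0\le\varphi'\le1$ and $\varphi=0$ on $(-\infty,0]$, and uniformly close to $r\mapsto r_+$. Define
\[
\mathcal W(x,t)=\int\varphi(D_c(x,t))\,\pi(\dd c).
\]

Suppose that the lemma fails. We claim that $\eps$, $\varphi$ and a number $w>\M(O)$ can be chosen so that $\mathcal W>w$ near the bottom and the two sides of $O$. On the bottom, the continuous functions $\int(D_c)_+\dd\pi$ increase as $\eps\to0$ to a limit that exceeds $\M(O)$ everywhere, so compactness applies. The bound extends to nearby times, because $h(\cdot,t)\to h(\cdot,s_0)$ uniformly. On the left side use $c>0$, and on the right side use $c<0$. In both cases $D_c\ge|c|\delta-c^2(s_1-s_0)-\theta$, and the hypothesis on $\delta$ applies.

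Let $\chi$ be smooth and nonincreasing, with values in $[0,1]$ and $\chi=0$ on $[w,\infty)$. Let $\zeta(t)$ equal $1$ until shortly before $s_1$, and then decrease to $0$ before $s_1$. Apply \eqref{eq_test} to
\[
G=\zeta\,\chi(\mathcal W)\,\varphi'(D_c)\qquad\text{and}\qquad E_c=A_c+\tfrac12R_c=\tfrac12|\alpha-c|\,(1,\alpha+c),
\]
and integrate against $\pi$. Since $\nabla D_c\cdot E_c=0$, no derivative falls on $\varphi'(D_c)$. With $\Phi=\int\varphi'(D_c)E_c\,\pi(\dd c)$ and $\Phi^t$ its time component, we get
\begin{equation}\label{eq_calib}
\iint_O(-\zeta')\,\chi(\mathcal W)\,\Phi^t+\iint_O\zeta\,\big(-\chi'(\mathcal W)\big)\,\nabla\mathcal W\cdot\Phi\ \le\ \M(O).
\end{equation}

We have $\nabla D_{c'}\cdot E_c=\frac12(\alpha-c')|\alpha-c|(c-c')$. Symmetrizing in $c$ and $c'$ gives
\[
\nabla\mathcal W\cdot\Phi=\frac14\iint\varphi'(D_c)\varphi'(D_{c'})\,(c-c')(\alpha-c)(\alpha-c')\big[\sgn(\alpha-c)-\sgn(\alpha-c')\big]\,\pi(\dd c)\pi(\dd c').
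\]
The integrand vanishes unless $\alpha$ lies between $c$ and $c'$, and then it is nonnegative. So the second term in \eqref{eq_calib} can be dropped.

For the first term, note that $\Phi^t\ge\frac12|\partial_x\mathcal W|$. For almost every $t$ the function $\mathcal W(\cdot,t)$ is absolutely continuous, and it exceeds $w$ at both ends of the interval. Hence
\[
\int\chi(\mathcal W)\,\Phi^t\,\dd x\ge\int_{\mathcal W(x_1,t)}^\infty\chi(r)\,\dd r.
\]
As $t\uparrow s_1$ we have $\mathcal W(x_1,t)\to0$, because $s_1$ is regular. Letting $\zeta$ tend to $\one_{\{t<s_1\}}$ gives $\int_0^\infty\chi\le\M(O)$. The left side can be made arbitrarily close to $w$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_compact}]
Let $I(h)\le M$. By Lemma \ref{Lemma_step} and continuity in time,
\[
h(x-\delta,s)\le h(x,t)\le h(x,s)\qquad\text{whenever }\psi(\delta,\theta,t-s)>M.
\]
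Since $h_0$ is fixed, this gives tightness and equicontinuity, so $\{I\le M\}$ is precompact. Now let $h_j\to h$ with $I(h_j)\le M$. It suffices to show that $\alpha_j\to\alpha$ in $L^2_{\rm loc}$ along a subsequence. Then $h$ is a weak solution, each $m_c$ converges in distributions, and $I(h)\le M$ by Fatou's lemma.

The $\alpha_j$ are bounded in $L^2_{\rm loc}$, because $\alpha_j^2=-\partial_th_j$ and $0\le h_j\le\theta$. Fix a test function $0\le\zeta\le1$ and apply \eqref{eq_test} with $G=\zeta(1-h_j/\theta)$ and $\lambda=1$. Here $A_c+R_c=(\alpha_j-c)_+(1,\alpha_j+c)$, and we obtain
\[
\frac c\theta\iint\zeta\,\alpha_j(\alpha_j-c)_+\le\|m_c^+\|+\iint|\nabla\zeta|\,(\alpha_j+\alpha_j^2).
\]
Every interval $[r,er]$ contains a $c$ with $\|m_c^+\|\le M$. It follows that the $\alpha_j^2$ are locally uniformly integrable.

Convergence in measure follows by Tartar's argument \cite{T}. For $0<a<b$ the fields $\int_a^bA_c\,\dd c$ are bounded, and their divergences are locally bounded measures. By Murat's lemma \cite{Mu} these divergences are precompact in $H^{-1}_{\rm loc}$. Write $\langle\cdot\rangle$ for the Young measure of a subsequence of $\alpha_j$. The div-curl lemma gives $\langle A_c\wedge A_{c'}\rangle=\langle A_c\rangle\wedge\langle A_{c'}\rangle$ for all $c,c'>0$, at almost every point. Since $\partial_cA_c=\one_{\{\alpha<c\}}(1,2c)$, differentiating in $c$ and $c'$ yields
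\[
\langle\one_{\{\alpha<c\}}\one_{\{\alpha<c'\}}\rangle=\langle\one_{\{\alpha<c\}}\rangle\,\langle\one_{\{\alpha<c'\}}\rangle
\]
for almost all $c,c'$. So the Young measure is a point mass.
\end{proof}

The next lemma turns single backward steps into a network. We will apply it both to weak solutions and to particle systems.

Fix $\eps,\tau>0$. Choose finitely many \emph{marked} times in $(0,T)$ so that each $t\in[\tau,T]$ has one in $[t-\tau,t]$. Given $g\in\C$, its \emph{targets} are the points $(x,g(x,t),t)$ with $t$ marked and $x=\max\{z:g(z,t)\le i\eps\}$, for integers $i$ with $0<i\eps<\theta$. Their number $q$, counted with multiplicity, does not depend on $g$. Put $\delta=\eps/(3q)$. Let $0<t_0<\dots<t_J<T$ be times with $t_0\le\tau$ such that $t_1,\dots,t_J$ include the marked ones.

\begin{lemma}\label{Lemma_assembly}
Suppose that $d(g(\cdot,0),h_0)\le\eps$, that $d(g(\cdot,s),g(\cdot,t))\le\eps$ for $|t-s|\le\tau$, and that $g$ satisfies \eqref{eq_cone2}. Consider a class of points of the graph of $g$ which contains the targets. Suppose that each point $Q$ of the class at a time $t_j$, $j\ge1$, has a predecessor $P$ in the class at time $t_{j-1}$, with $|x_Q-x_P|\le\delta$ and $y_P\le y_Q$.

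Then one can select at most $qJ$ of the segments $[P,Q]$ so that terminal points at equal times are more than $3\delta$ apart in $x$, and so that translates of these segments form a network $F$ with $d(g,h_F)\le C\eps$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Work backward in time. At time $t_j$, $j\ge1$, list the targets at that time and the predecessors of the points kept at time $t_{j+1}$. Scan the list from left to right. Keep the first point, and keep a later point only if it is more than $3\delta$ to the right of the last kept one. Join each kept point to its predecessor. Each discarded point ends the line of ancestors of one target, so there are at most $q$ discards in total. A discarded point, moved left by $3\delta$, is dominated by a kept one.

Let $q_j$ be the number of discards at times $t_1,\dots,t_{j-1}$. Translate the segments ending at time $t_j$ by $(-2\eps-3\delta q_j,\,2\eps,\,0)$. For $j\ge2$, every initial point is now dominated by a terminal point. For $j=1$ the required inequality follows from $h^0\le h_0$ and $d(g(\cdot,t_0),h_0)\le2\eps$. So we have a network.

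Every target, translated by $(-3\eps,2\eps,0)$, is dominated by a terminal point. Hence $h_F(x-3\eps,t)\le g(x,t)+3\eps$ at marked times. Since $h_F$ is nonincreasing in time and $h_F\le h_0$, this extends to all times with $C\eps$ in place of $3\eps$. Conversely, every point $P'$ of a translated edge satisfies $h_{P'}\ge h_P$, where $P$ is the original initial point, which lies on the graph of $g$. So \eqref{eq_cone2} gives $h_{P'}(x,t)\ge g(x-\eps,t)-\eps$. Applied with $s=0$, it also gives $h^0(x,t)\ge g(x-2\eps,t)-2\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_approx}]
Apply Lemma \ref{Lemma_assembly} to $g=h$, with $\tau$ small and all times regular. The hypothesis \eqref{eq_cone2} follows from \eqref{eq_HL}. If the mesh of the times $t_j$ is small enough, Lemma \ref{Lemma_step} provides predecessors. The rectangles $O$ of the selected segments are disjoint, so $\cost(F)\le\M(\rr\times(0,T))=I(h)$.
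\end{proof}

\section{Large deviation theorem}\label{Sec_LDP}

\subsection{Statement and heuristics}

An edge $[P,Q]$ stands for the event that the particles with heights between $y_P$ and $y_Q$ carry a signal over the distance $N(x_Q-x_P)$. By Lemma \ref{Lemma_onepoint} this has probability about $e^{-N\psi(Q-P)}$. Edges that use different particles or different times are independent, and away from the edges the system follows the entropy solution. The next two propositions make this precise.

\begin{proposition}\label{Prop_upper}
Let $U$ be a subsolution with nonnegative drifts and deterministic initial data converging to $h_0$. Assume that it satisfies the conclusion of Lemma \ref{Lemma_cone}. For all $M,\eps>0$,
\[
\pp\big(d(h^U,\{I\le M+1/M\})>\eps\big)\le e^{-NM+o(N)}.
\]
The same holds with any fixed positive number in place of $1/M$.
\end{proposition}

\begin{proposition}\label{Prop_lower}
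In the setting of Theorem \ref{Thm_local}, for every network $F$ and $\eps>0$,
\[
\pp\Big(d(h^Z,h_F)\le\eps,\ \sup_{t\le NT}|B_1(t)|\le\eps N\Big)\ge e^{-N\cost(F)-o(N)}.
\]
\end{proposition}

Since the level sets of $I$ are compact, Proposition \ref{Prop_upper} gives the upper bound for closed sets. Proposition \ref{Prop_lower} and Theorem \ref{Thm_approx} give the lower bound for open sets. This proves Theorem \ref{Thm_local}. The bound on $B_1$ is included for use in Section \ref{Sec_edge}.

\subsection{Upper bound}

\begin{proof}[Proof of Proposition \ref{Prop_upper}]
We apply Lemma \ref{Lemma_assembly} to $g=h^U$. Take $K=M+1$ and choose $\tau$ from Lemma \ref{Lemma_modulus} with accuracy $\eps$. This fixes the marked times, $q$ and $\delta$. Then choose the times $t_j$ so that Lemma \ref{Lemma_modulus} applies with accuracy $\delta/2$. We discard the exceptional events of Lemmas \ref{Lemma_modulus} and \ref{Lemma_cone}, whose total probability is $O(e^{-KN})$.

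The class consists of the points $\big(U_k(Nt_j)/N,\ \theta(k-1)/N,\ t_j\big)$. The predecessor of such a point is given by the maximizing index $l$ in Lemma \ref{Lemma_max}. The increment $x_Q-x_P$ is at most $L_{l,k}(Nt_{j-1},Nt_j)/N+o(1)$, hence at most $\delta$. It is at least $-\delta$, by Lemma \ref{Lemma_modulus}(b) and $U_l\le U_k$. We obtain a network $F$ with $d(h^U,h_F)\le C\eps$.

Two selected segments in the same time step use disjoint index intervals $[l,k]$ and $[l',k']$. Indeed, if $U_{k'}(Nt_j)>U_k(Nt_j)+3\delta N$, then
\[
U_{l'}(Nt_{j-1})>U_k(Nt_j)+2\delta N>U_k(Nt_{j-1}),
\]
so $l'>k$. By monotonicity and uniform continuity of $\psi$,
\begin{equation}\label{eq_costsum}
N\cost(F)\le\sum\psi\big(L_{l,k}(Nt_{j-1},Nt_j),\ \theta(k-l+1),\ N(t_j-t_{j-1})\big)+o(N),
\end{equation}
where the sum runs over the selected segments.

Fix any family of at most $qJ$ triples $(l,k,j)$ whose index intervals are disjoint for each $j$. The corresponding summands are independent. By Lemma \ref{Lemma_onepoint}(i), each is stochastically bounded by a standard exponential variable. There are only polynomially many families in $N$. So the sum in \eqref{eq_costsum} exceeds $NM$ with probability at most $e^{-NM+o(N)}$. Otherwise $I(h_F)\le M+o(1)$ by Proposition \ref{Prop_network}. As $\eps$ is arbitrary, the claim follows.
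\end{proof}

\subsection{Lower bound}

Forcing all edges at once could push the system beyond $h_F$. We therefore force an edge only when the system is not already ahead of it.

\begin{proof}[Proof of Proposition \ref{Prop_lower}]
Fix a small $\delta>0$ and $K=\cost(F)+1$. Let $\mathcal R$ be the event on which the conclusions of Lemma \ref{Lemma_modulus} hold with accuracy $\delta$, and those of Lemma \ref{Lemma_cone} with accuracy $\delta/4$. Here we use a partition $0=s_0<\dots<s_n=T$ that contains the times of $F$. We subdivide the edges at these times, which changes neither $h_F$ nor the cost. We take the partition so fine that $|x_Q-x_P|\le\delta$ on every edge.

Translate all edges by $(-\delta,\delta,0)$. In the rest of the proof, vertices and edges are the translated ones, while $h_F$ keeps its meaning. For a vertex $P$ put $k(P)=\lceil Ny_P/\theta\rceil$. If $y_P\le\theta$, say that $P$ is \emph{reached} when $Z_{k(P)}(Nt_P)\ge Nx_P$.

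Consider a step $[s_j,s_{j+1}]$, and write $L_{l,k}=L_{l,k}(Ns_j,Ns_{j+1})$. Call an edge $[P,Q]$ of this step \emph{active} if
\[
y_Q\le\theta\qquad\text{and}\qquad Z_{k(Q)}(Ns_j)\le N(x_P+2\delta).
\]
Let $\mathcal G_j$ be the event that the following hold:
\begin{enumerate}[(1)]
\item $L_{k(P),k(Q)}\ge N(x_Q-x_P)$ for every active edge;
\item $L_{l,k}\le N\big(2\sqrt{\theta(k-l)(s_{j+1}-s_j)/N}+\delta/2n\big)$ whenever $[l,k]$ avoids the intervals $[k(P),k(Q)]$ of all active edges;
\item $B_1$ oscillates by at most $\delta N/n$ during the step.
\end{enumerate}

Condition on the past, which determines the active edges. The events in (1) are preserved when nondecreasing piecewise linear functions are added to the $B_k$, by comparison. So their conditional probabilities given finitely many independent increments are monotone. Harris' inequality and martingale convergence then show that they are positively correlated. Conditions (2) and (3) involve other Brownian motions, since $k(P)\ge2$ for large $N$. They have probability tending to one, by Lemma \ref{Lemma_onepoint}(i). By Lemma \ref{Lemma_onepoint}(ii) and the choice of $K$,
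\[
\pp\Big(\mathcal R\cap\bigcap_j\mathcal G_j\Big)\ge e^{-N\cost(F)-o(N)}.
\]
We show that $d(h^Z,h_F)\le C\delta$ on this event for large $N$.

First, all vertices of height at most $\theta$ are reached. For initial points at the first time of the network this follows from \eqref{eq_cone2} with $s=0$ and the convergence of the initial data. The property passes from a vertex to those it dominates. It passes along an active edge by (1) and \eqref{eq_super}. For an inactive edge with $y_Q\le\theta$, Lemma \ref{Lemma_modulus}(b) gives $Z_{k(Q)}(Ns_{j+1})\ge N(x_P+\delta)\ge Nx_Q$. Now apply \eqref{eq_cone2} from the reached vertices and from time zero. Since each edge has horizontal length at most $\delta$, and $h^Z\le\theta$, we get
\[
h^Z(x-C\delta,t)\le h_F(x,t)+C\delta\qquad\text{for all }x,t.
\]

Second, we prove by induction on $j$ that
\begin{equation}\label{eq_invariant}
h_F\big(Z_k(Ns_j)/N-4\delta-j\delta/n,\ s_j\big)\le\theta k/N+\delta\qquad\text{for all }k\le N.
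\end{equation}
For $j=0$ this follows from the convergence of the initial data. For the induction step, let $l$ be the maximizer in Lemma \ref{Lemma_max}. If $[l,k]$ avoids the active intervals, use (2), the induction hypothesis for $l$, and \eqref{eq_HL} for $h_F$. Otherwise $l\le k(Q)$ and $k\ge k(P)$ for some active edge. By Lemma \ref{Lemma_modulus}(a),
\[
Z_k(Ns_{j+1})\le Z_{k(Q)}(Ns_j)+\delta N+o(N)\le N(x_P+4\delta).
\]
Also $h_F(x_P,s_{j+1})\le y_P\le\theta k/N$. This proves \eqref{eq_invariant}.

Finally, \eqref{eq_invariant}, Lemma \ref{Lemma_modulus}(b) and the monotonicity of $h_F$ in time give $h_F(x-C\delta,t)\le h^Z(x,t)+C\delta$ for all $x,t$.
\end{proof}

\subsection{The edge of the multilevel process}\label{Sec_edge}

From now on $U_k=X^k_k$, $B_k=W^k_k$ and $g_k=U_k-U_{k-1}$. By \eqref{eq_drift}, the upper bound in Theorem \ref{Thm_edge} follows from Proposition \ref{Prop_upper} and the next lemma. It says that the other particles cannot slow the edge down at a cost of order $N$.

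\begin{lemma}\label{Lemma_edgecone}
The conclusion of Lemma \ref{Lemma_cone} holds for $U$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lemma_modulus}(b) it suffices to prove \eqref{eq_cone1} for times in a fixed finite subset of $[\tau,T]$, where $\tau>0$. All time integrals below are over $[N\tau,NT]$.

\emph{Step 1.} We use the forward-backward decomposition of \cite{LZ}. Let $b$ be the drift in \eqref{eq_X} for the first $N$ levels. The time reversal of $X$ on $[N\tau,NT]$ is a diffusion with unit noise and drift $\hat b=\nabla\log p_t-b$. As $b$ is singular, we recall the reason. On paths that stay in a compact set without collisions, the law of $X$ has density
\[
p_{N\tau}(X(N\tau))\exp\Big(\int b\circ\dd X-\frac12\int(|b|^2+\dive b)\,\dd t\Big)
\]
with respect to Wiener measure with Lebesgue initial law. The Fokker--Planck equation for $p_t$ turns this into the same expression for the reversed path, with $p_{NT}$ and $\hat b$. Such paths exhaust the probability, since there are no collisions.

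Add the forward and backward equations for $U_1,\dots,U_N$. It follows that the time integral of $\sum_k\partial\log p_t/\partial x^k_k$ along $X$ is a sum of two centered Gaussian variables, each of variance at most $N^2T$. By \eqref{eq_density} and \eqref{eq_Psi},
\[
\sum_{k=1}^N\frac{\partial\log p_t}{\partial x^k_k}=\sum_{i<N}\frac\theta{U_N-X^N_i}-\frac{U_N}t+(\theta-1)\sum_{k=2}^N\Gamma_k,\qquad\Gamma_k=\Psi_k(U_{k-1})-\Psi_k(U_k).
\]
The first sum on the right is positive. By Lemma \ref{Lemma_modulus}(b), $U_N\le CN$ up to time $NT$ with the required probability. Hence, for any $K$ and large $N$,
\begin{equation}\label{eq_Gamma}
\pp\Big(\int\sum_k\Gamma_k\,\dd t>N^{7/4}\Big)\le e^{-KN}.
\end{equation}

\emph{Step 2.} Substitute $\sigma=1/(z-r)$ in \eqref{eq_Psi}. Then $\Psi_k(z)$ is the length of a subset of $(0,\infty)$, and $-\Psi_k'(z)$ is the integral of $2\sigma$ over that subset. So $-\Psi_k'\ge\Psi_k^2$. Since $\Psi_k$ is convex, $\Gamma_k\ge g_k\Psi_k(U_k)^2$.

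Put $\eta=\eps/2$, $u_1=0$, and $u_k=(f(g_k+\eta)-b_k)_+$ for $k\ge2$. By \eqref{eq_drift}, $u_k$ is at most $(\theta-1)/\eta$ and at most $(\theta-1)\Psi_k(U_k)$. We claim that
\begin{equation}\label{eq_u}
u_k^2\le4(\theta-1)^2\,\Gamma_k/\eta.
\end{equation}
For $g_k\ge\eta$ this follows from the second bound. If $g_k<\eta$ and $u_k>0$, then $\Psi_k(U_k)>1/(2g_k)$. So $\Gamma_k\ge1/(4\eta)$, and the first bound applies.

\emph{Step 3.} The process $U_k+k\eta$ is a supersolution for the noise $\tilde B_k=B_k-\int u_k\,\dd t$. Therefore \eqref{eq_cone1} can fail at our finitely many times only if some $L_{l,k}$ with $k-l\ge\eps N$, computed from $\tilde B$, is below its typical value by $\eps N/2$. Call this event $\mathcal B$. Under the Girsanov measure $\tilde\pp$ that makes $\tilde B$ Brownian, Lemma \ref{Lemma_onepoint}(iii) gives $\tilde\pp(\mathcal B)\le e^{-\gamma N^2}$ for some $\gamma>0$. By the Cauchy--Schwarz inequality,
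\[
\pp\Big(\mathcal B,\ \int\sum_ku_k^2\,\dd t\le\Lambda\Big)\le\tilde\pp(\mathcal B)^{1/2}e^{\Lambda/2}.
\]
By \eqref{eq_Gamma} and \eqref{eq_u} we may take $\Lambda=CN^{7/4}$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{Thm_edge}]
We first move the top line away from the second line at a small cost. After that the nonlocal drift is negligible.

Let $I(h)<\infty$, $\eps>0$ and $K=I(h)+2$. Choose $t_*>0$ so small that $h$ changes by at most $\eps$ over time intervals of length $t_*$. We also require that Lemma \ref{Lemma_modulus}(b) holds for $U$ with $\delta=\eps$ and $\tau=t_*$. For small $\kappa>0$ put $s_*=\frac\kappa4\sqrt{t_*/\theta}<t_*$. Then
\begin{equation}\label{eq_kick}
\kappa+2\sqrt{y(t-s_*)}\ge2\sqrt{yt}+\kappa/2\qquad\text{for }0\le y\le\theta,\ t\ge t_*.
\end{equation}
Consider three independent events.
\begin{enumerate}[(1)]
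\item $B_1(Ns_*)\ge\kappa N$, and $B_1\ge3\kappa N/4$ on $[Ns_*,Nt_*]$. This has probability at least $\exp(-2\kappa N\sqrt{\theta/t_*}-o(N))$.
\item The process $\tilde Z_k(t)=L_{1,k}(Nt_*,Nt_*+t)$ satisfies $d(h^{\tilde Z},h)\le\eps$, and $|\tilde Z_1|\le\kappa N/4$ on $[0,NT]$. By Proposition \ref{Prop_lower} and Theorem \ref{Thm_approx}, this has probability at least $e^{-NI(h)-o(N)}$.
\item The solution of \eqref{eq_Z} with indices $k\ge2$, started from zero and driven by the $W^k_{k-1}$, stays below $N(2\sqrt{\theta kt/N}+\kappa/8)$ at time $Nt$, for all $k\le N$ and $t\le T$. By Lemmas \ref{Lemma_onepoint}(i) and \ref{Lemma_modulus}, this has probability tending to one.
\end{enumerate}
For small $\kappa$, the exponential order of the probability of their intersection is unchanged if we remove the exceptional events of Lemmas \ref{Lemma_modulus} and \ref{Lemma_edgecone}. We use the latter lemma with an accuracy $\eps'$ much smaller than $\kappa^2$.

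On the remaining event,
\[
U_k(Nt)\ge N\big(2\sqrt{\theta kt/N}+\kappa/4\big)\qquad\text{for all }k\le N,\ t_*\le t\le T.
\]
For $k-1\ge\eps'N$ this follows from \eqref{eq_cone1} with $l=1$, $s=s_*$, and from \eqref{eq_kick}. For smaller $k$ it follows from $U_k\ge B_1\ge\kappa N/2$. The second line is a subsolution, so (3) gives $U_k-X^k_{k-1}\ge\kappa N/8$ after time $Nt_*$.

By \eqref{eq_drift}, the drift of $U_k$ then differs from $f(g_k)$ by $O(1/N)$. Also $|U_k|\le\eps N$ up to time $Nt_*$. Comparison gives $|U_k(Nt_*+t)-\tilde Z_k(t)|\le\eps N+O(1)$, and so $d(h^U,h)\le C\eps$. Letting $N\to\infty$ and then $\kappa\to0$ proves the lower bound.
\end{proof}

\section{Appendix: Properties of the rate function}\label{Sec_app}

We show that for bounded densities a single entropy determines $I$.

\begin{proposition}\label{Prop_single}
Let $h$ be a weak solution with initial profile $h_0$ and with $\alpha$ locally bounded on $\rr\times(0,T)$. Then $I(h)=\|\mu^+\|$, with $\mu$ as in Theorem \ref{Thm_PDE}.
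\end{proposition}

\begin{proof}
On an open set where $\alpha\le r$, we have $m_c=0$ for $c\ge r$. Integrating in $c$ and using \eqref{eq_HJ} gives $\mu=\int_0^rm_c\,\dd c/c$ there. Hence $\|\mu^+\|\le I(h)$.

Conversely, let $\|\mu^+\|<\infty$. It suffices to prove Lemma \ref{Lemma_step} with $\mu^+$ in place of $\M$ and $\|\mu^+\|$ in place of $I(h)$. The proof of Theorem \ref{Thm_approx} then gives networks of cost at most $\|\mu^+\|$ whose profiles converge to $h$. Propositions \ref{Prop_network} and \ref{Prop_compact} yield $I(h)\le\|\mu^+\|$.

We keep the notation of Lemma \ref{Lemma_step}. Now $h$ is Lipschitz on $O$, so we may take $\varphi(r)=r_+$. We also take $1/\eps\ge\sup_O\alpha$. For $t<s_1$, the function $c\mapsto D_c(x,t)$ is a concave quadratic whose maximum is nonnegative by \eqref{eq_HL}. Its roots $a\le b$ depend continuously on $(x,t)$. Define
\[
\lambda_c=\begin{cases}\frac12\one_{\{a<c<b\}}+\one_{\{c\ge b\}},&\eps\le c\le1/\eps,\\[2pt] 0,&0<c<\eps,\\[2pt] \frac12\one_{\{a<c<b\}},&-1/\eps\le c\le-\eps.\end{cases}
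\]
For fixed $c$, the coefficient $\lambda_c$ changes only where $D_c=0$. So $\lambda_cD_c$ is locally Lipschitz, and $\lambda_cR_c$ is its rotated gradient almost everywhere. It follows that the field
\[
\tilde\Phi=\int(A_c+\lambda_cR_c)\,\frac{\dd c}{|c|},
\]
with the integral over these three ranges of $c$, has divergence $\mu$.

We have $\tilde\Phi=\Phi+\int_0^{1/\eps}\omega_c\,(1,\alpha+c)\,\dd c/c$. Here $\omega_c=(c-\alpha)_+$ if $c<\eps$ or $c\le a$, $\omega_c=(\alpha-c)_+$ if $c\ge\max(b,\eps)$, and $\omega_c=0$ otherwise. Suppose that $\omega_c>0$, and let $c'\in(a,b)$ with $|c'|\ge\eps$. In each case $c'$ lies on the same side of both $\alpha$ and $c$. Hence
\[
\nabla D_{c'}\cdot(1,\alpha+c)=(\alpha-c')(c-c')\ge0.
\]
Therefore $\tilde\Phi^t\ge\Phi^t$ and $\nabla\mathcal W\cdot\tilde\Phi\ge\nabla\mathcal W\cdot\Phi$. Testing $\dive\tilde\Phi=\mu$ against $\zeta\chi(\mathcal W)$ gives \eqref{eq_calib} with $\mu^+(O)$ on the right. The rest of the proof of Lemma \ref{Lemma_step} is unchanged.
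\end{proof}

\end{document}
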